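\documentclass[11pt,letterpaper]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=0.72in,includefoot]{geometry}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ex}{\operatorname{ex}}
\newcommand{\N}{\operatorname{N}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\F}{\mathbb{F}}

\title{A counterexample to Erd\H{o}s's conjecture on graphs of girth five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{center}
  \begin{minipage}{0.88\textwidth}
    \begin{center}
      \textbf{Abstract}
    \end{center}
    Let $\ex(n,\{C_3,C_4\})$ be the largest number of edges in an $n$-vertex graph with no triangle and no four-cycle. Erd\H{o}s conjectured in 1975 that bipartite graphs are asymptotically extremal, that is, $\ex(n,\{C_3,C_4\})=(1+o(1))(n/2)^{3/2}$. We disprove this conjecture by an explicit construction, which gives
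\[
  \limsup_{n\to\infty}\frac{\ex(n,\{C_3,C_4\})}{(n/2)^{3/2}}\ge\frac{317}{84\sqrt{14}}>1.0085.
\]
Bipartite graphs also fail to be asymptotically extremal when $C_4$ is replaced by $K_{2,s}$ for any even $s$, and when long even cycles are counted in place of edges. The construction rests on a trace decomposition of a plane of characteristic two: one set of deleted lines makes room for several disjoint polarity graphs on the points, and these more than repay the deletion.
  \end{minipage}
\end{center}

\medskip
\noindent\textbf{Keywords.} Tur\'an number; Zarankiewicz number; girth; even cycle; polarity graph; generalized Tur\'an number.

\noindent\textbf{2020 Mathematics Subject Classification.} 05C35, 05C38, 05B25.

\section{Introduction}

Let $\mathcal H$ be a family of graphs. The Tur\'an number $\ex(n,\mathcal H)$ is the largest number of edges in an $n$-vertex graph with no subgraph in $\mathcal H$, and the Zarankiewicz number $z(n,\mathcal H)$ is the same maximum taken over bipartite graphs. If copies of a graph $F$ are counted in place of edges, we write $\ex(n,F,\mathcal H)$ and $\ex_{bip}(n,F,\mathcal H)$. A recurring question about forbidden cycles is whether the restriction to bipartite hosts changes the leading term.

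For cycle counts, Gerbner, Gy\H{o}ri, Methuku and Vizer~\cite{GGMV} expected that it does not in the case of $\ex(n,C_6,C_8)$. Chen and Deng~\cite{ChenDeng} confirmed this and found the exact value for large $n$. Liu and Wu~\cite{LiuWu} then showed that a complete bipartite graph is asymptotically extremal for $\ex(n,C_{2\ell},C_{2k})$ whenever $k>\ell\ge2$, and Han and Chen~\cite{HanChen} obtained the exact result in this range. In all these cases, odd cycles in the host affect only lower-order terms.

This paper concerns the classical question of this kind. It is well known~\cite{KST,ERS,Brown} that
\[
  z(n,C_4)=(1+o(1))\Big(\frac n2\Big)^{3/2}
  \qquad\text{and}\qquad
  \ex(n,C_4)=(1+o(1))\frac{n^{3/2}}{2}.
\]
The second bound is attained by polarity graphs, in which almost every edge lies in a triangle. Erd\H{o}s~\cite{Erdos1975} conjectured that forbidding triangles removes the whole advantage over bipartite graphs:
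\begin{equation}\label{eq:conjecture}
  \ex(n,\{C_3,C_4\})=(1+o(1))\Big(\frac n2\Big)^{3/2}.
\end{equation}

The corresponding statement is true for every other odd cycle. Erd\H{o}s and Simonovits~\cite{ErdosSimonovits} proved it for $\{C_4,C_5\}$, and Keevash, Sudakov and Verstra\"ete~\cite{KSV} proved it for $\{C_4,C_k\}$ with any odd $k\ge5$. On the other hand, Allen, Keevash, Sudakov and Verstra\"ete~\cite{AKSV} showed that $\ex(n,\{C_3,K_{2,s}\})$ exceeds $z(n,K_{2,s})$ by a constant factor for every odd $s\ge3$ and infinitely many $n$. This led them to conjecture that \eqref{eq:conjecture} is false, and indeed that the ratio $\ex(n,\{C_3,C_4\})/z(n,C_4)$ has lower limit greater than $1$. For $C_4$ itself, the earlier improvements on the bipartite bound known to us are of lower order. Parsons~\cite{Parsons} gained $\Omega(n)$ edges for infinitely many $n$, and Ma and Yang~\cite{MaYang} proved that
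\[
  \ex(n,\{C_3,C_4\})\ge z(n,C_4)+\Omega(n^{5/4}).
\]

We improve the leading term, and so disprove \eqref{eq:conjecture}. Put
\[
  \gamma:=\frac{317}{84\sqrt{14}}=1.00859\ldots.
\]

\begin{theorem}\label{thm:main}
For every $q=4^k$ with $k\ge2$, there is a $\{C_3,C_4\}$-free graph with
\[
  \frac74q^2-q\quad\text{vertices}
  \qquad\text{and}\qquad
  \frac{317}{384}q^3-\frac78q^2+\frac16q\quad\text{edges}.
\]
Consequently,
\[
  \limsup_{n\to\infty}\frac{\ex(n,\{C_3,C_4\})}{(n/2)^{3/2}}\ge\gamma.
\]
Moreover, $\ex(n,\{C_3,C_4\})\ge1.004\,z(n,C_4)$ for all $n$ in a set of positive lower density.
\end{theorem}

The construction extends to $K_{2,s}$ for every even $s$. Together with~\cite{AKSV}, this shows that the analogue of Erd\H{o}s's conjecture fails for every $K_{2,s}$ with $s\ge2$.

\begin{theorem}\label{thm:k2s}
For every even $s\ge2$,
\[
  \limsup_{n\to\infty}\frac{\ex(n,\{C_3,K_{2,s}\})}{z(n,K_{2,s})}>1.
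\]
\end{theorem}

The gain also carries over to cycle counts, where it grows exponentially with the length of the cycle.

\begin{corollary}\label{cor:cycles}
For every $\ell\ge3$,
\[
  \limsup_{n\to\infty}\frac{\ex(n,C_{2\ell},\{C_3,C_4\})}{\ex_{bip}(n,C_{2\ell},C_4)}\ge\frac{\gamma^{2\ell}}2.
\]
The right-hand side is greater than $1$ for $\ell\ge41$.
\end{corollary}

The source of the gain can be seen from a first-order calculation. The incidence graph of a plane of order $q$ has about $2q^2$ vertices and $q^3$ edges. Deleting a small proportion $\delta$ of the lines removes about $\delta q^3$ edges. It also lowers the benchmark $(n/2)^{3/2}$ by about $\frac34\delta q^3$, so the net cost is only $\frac14\delta q^3$. We split the points into about $1/\delta$ classes and put a polarity graph on each class. This is done in such a way that the two ends of every new edge, and of every new two-edge path, lie on a deleted line. The new graphs have about $\frac12\delta q^3$ edges in total, and about $\frac13\delta q^3$ remain after one edge is removed from each of their triangles. Since $\frac13>\frac14$, the exchange is profitable. Theorem~\ref{thm:main} uses $\delta=\frac14$.

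Several ingredients have precedents. Inserting edges between points that have no common neighbor is the idea behind the bound of Ma and Yang~\cite{MaYang}, and behind constructions of small regular graphs of girth five such as those of Funk~\cite{Funk}. Triangles in polarity graphs were studied by Parsons~\cite{Parsons} and, in even characteristic, by Mattheus, Pavese and Storme~\cite{MPS}. The passage from $C_4$ to $K_{2,s}$ by a multiplicative subgroup is due to F\"uredi~\cite{Furedi}. What is new is that a positive proportion of the lines is deleted, and that these same lines serve all the classes at once.

Our construction needs a subfield of bounded size, so the orders it produces grow geometrically. We therefore do not prove the lower-limit statement conjectured in~\cite{AKSV}, and we do not claim that $\gamma$ is optimal.

Section~2 describes the trace decomposition, defines the graphs, bounds their codegrees and locates their triangles. Section~3 removes the triangles and counts the remaining edges, which proves the three results above.

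\section{The trace decomposition}

Throughout this section, $r\ge4$ is a power of $2$, and $q=r^k$ with $k\ge2$. We fix a divisor $t$ of $r-1$ and let $H$ be the subgroup of order $t$ in $\F_r^*$. Theorem~\ref{thm:main} needs only the case $r=4$, $t=1$, $H=\{1\}$.

Let $\Tr\colon\F_q\to\F_r$ be the trace map, and fix $\theta\in\F_q\setminus\F_r$. The trace form is nondegenerate, and $1,\theta$ are linearly independent over $\F_r$. Hence the $\F_r$-linear map
\begin{equation}\label{eq:label}
  \F_q\to\F_r^2,\qquad x\mapsto(\Tr(x),\Tr(\theta x))
\end{equation}
is onto, and each of its fibers has $q/r^2$ elements. Put
\[
  \mathcal A:=\{1\}\cup\{\theta+c:c\in\F_r\},
\]
and define
\[
  X_1:=\{x\in\F_q^*:\Tr(x)=0\},\qquad
  X_{\theta+c}:=\{x\in\F_q^*:\Tr(x)\ne0,\ \Tr(\theta x)=c\Tr(x)\}.
\]

\begin{lemma}\label{lem:basic}
The $r+1$ sets $X_\alpha$, $\alpha\in\mathcal A$, partition $\F_q^*$, and each is invariant under multiplication by $\F_r^*$. Their sizes are
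\[
  |X_1|=\frac qr-1
  \qquad\text{and}\qquad
  |X_\alpha|=\frac{(r-1)q}{r^2}\quad\text{for }\alpha\ne1.
\]
Finally,
\begin{equation}\label{eq:trace-zero}
  \Tr(\alpha x)=0\qquad\text{for all }\alpha\in\mathcal A\text{ and }x\in X_\alpha.
\end{equation}
\end{lemma}

\begin{proof}
An element $x$ with $\Tr(x)\ne0$ lies in $X_{\theta+c}$ for exactly one $c$, namely $c=\Tr(\theta x)/\Tr(x)$. This gives the partition, and the invariance follows from the $\F_r$-linearity of $\Tr$. The set $X_1\cup\{0\}$ is a union of $r$ fibers of \eqref{eq:label}, and each other $X_\alpha$ is a union of $r-1$ fibers.

For $\alpha=1$, equation \eqref{eq:trace-zero} holds by definition. For $x\in X_{\theta+c}$, we have $\Tr((\theta+c)x)=2c\Tr(x)=0$, because the characteristic is two.
\end{proof}

For vectors $u=(u_1,u_2)$ and $v=(v_1,v_2)$ in $\F_q^2$, write
\[
  [u,v]:=u_1v_2+u_2v_1.
\]
In characteristic two this is the determinant, and it is both symmetric and alternating. For $u\ne0$, let $Hu:=\{hu:h\in H\}$ be the orbit of $u$ under $H$. Define
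\[
  P_\alpha:=\{Hu:u_1\in X_\alpha\},\qquad
  P:=\bigcup_{\alpha\in\mathcal A}P_\alpha,\qquad
  L:=\{Hw:\Tr(w_1)\ne0\}.
\]
We regard $P$ and $L$ as disjoint sets and call their elements \emph{points} and \emph{lines}. The sets $P_\alpha$ are the \emph{classes}. The graph $G=G(q,r,t)$ has vertex set $P\mathbin{\dot\cup}L$ and the following edges.
\begin{enumerate}
  \item[(i)] A point $Hu$ and a line $Hw$ are adjacent if $[u,w]\in H$.
  \item[(ii)] Two points $Hu,Hv$ of the same class $P_\alpha$ are adjacent if $\alpha[u,v]\in H$.
\end{enumerate}
These conditions do not depend on the chosen representatives. Condition (ii) is symmetric, and it creates no loops because $[u,u]=0$. There are no edges inside $L$ or between different classes.

\begin{lemma}\label{lem:degrees}
We have
\[
  |P_\alpha|=\frac{q|X_\alpha|}{t},\qquad
  |P|=\frac{q(q-1)}{t},\qquad
  |L|=\frac{(r-1)q^2}{rt}.
\]
Every line has degree $q-1$. Every point of $P_\alpha$ has $(r-1)q/r$ neighbors in $L$ and $|X_\alpha|$ neighbors in $P_\alpha$. In particular, $G$ has maximum degree at most $q$, and
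\[
  e(P,L)=\frac{(r-1)q^2(q-1)}{rt},\qquad
  e(G[P_\alpha])=\frac{q|X_\alpha|^2}{2t}.
\]
\end{lemma}

\begin{proof}
Every orbit has $t$ elements, which gives the numbers of vertices. Let $a\in\F_q^2$ satisfy $a_1\ne0$, and let $Y\subseteq\F_q^*$ be invariant under $H$. For each $v_1\in Y$, exactly $t$ values of $v_2$ satisfy $[a,v]\in H$. Thus exactly $|Y|$ orbits $Hv$ satisfy $v_1\in Y$ and $[a,v]\in H$.

For a line $Hw$, apply this with $a=w$ and $Y=\F_q^*$. For a point $Hu\in P_\alpha$, apply it first with $a=u$ and $Y=\{x:\Tr(x)\ne0\}$, and then with $a=\alpha u$ and $Y=X_\alpha$. This gives the degrees, and the other assertions follow.
\end{proof}

\subsection{Codegrees}

To each vertex $x$ of $G$ we attach an orbit $x^*$, by
\[
  x^*:=
  \begin{cases}
    Hw,&\text{if }x\text{ is the line }Hw,\\
    H(\alpha u),&\text{if }x\text{ is the point }Hu\in P_\alpha.
  \end{cases}
\]
The definition of $G$ and equation \eqref{eq:trace-zero} give two properties.
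\begin{enumerate}
  \item[(a)] If $x$ is adjacent to a point $Hv$, then $[a,v]\in H$ for every $a\in x^*$.
  \item[(b)] For $a\in x^*$, we have $\Tr(a_1)=0$ if and only if $x$ is a point.
\end{enumerate}
Geometrically, the neighbors of a point in its own class lie on one of the deleted lines.

\begin{lemma}\label{lem:codegree}
Any two distinct vertices of $G$ have at most $t$ common neighbors. Thus $G$ is $K_{2,t+1}$-free.
\end{lemma}

\begin{proof}
We first note that, for distinct orbits $Ha$ and $Hb$, at most $t$ orbits $Hv$ satisfy
\begin{equation}\label{eq:two-equations}
  [a,v]\in H\qquad\text{and}\qquad[b,v]\in H.
\end{equation}
Indeed, if $b=ca$ for a scalar $c$, then $c\notin H$ and there is no solution. Otherwise $v\mapsto([a,v],[b,v])$ is a bijection of $\F_q^2$, so there are $t^2$ solutions, and they form $t$ orbits.

Let $x,y$ be distinct vertices, and suppose first that $x$ is a line. Then all their common neighbors are points. Moreover $x^*\ne y^*$; this is clear if $y$ is a line, and follows from (b) if $y$ is a point. Write $x^*=Ha$ and $y^*=Hb$. By (a), every common neighbor $Hv$ satisfies \eqref{eq:two-equations}, so there are at most $t$ of them.

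Suppose next that $x=Ha$ and $y=Hb$ are both points, with $x\in P_\alpha$. The map $\xi\mapsto\xi^*$ is injective on the neighborhood of $x$. To see this, observe that it is the identity on lines, that it is multiplication by the fixed scalar $\alpha$ on the points adjacent to $x$, and that a line and a point have different images by (b). If $\xi$ is a common neighbor of $x$ and $y$, then the orbit $\xi^*$ satisfies \eqref{eq:two-equations} by (a). Hence there are again at most $t$ common neighbors.
\end{proof}

\subsection{Triangles}

The next lemma shows that each edge inside a class also lies along a deleted line.

\begin{lemma}\label{lem:triangles}
Every triangle of $G$ is contained in a single class $P_\alpha$. If $t=1$, then an edge $uv$ of $G[P_\alpha]$ lies in a triangle if and only if $u_1+v_1\in X_\alpha$, and in that case its only triangle is $\{u,v,u+v\}$.
\end{lemma}

\begin{proof}
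Since $L$ is independent, every triangle contains two adjacent points $Hu,Hv$. They belong to the same class $P_\alpha$, and $[u,v]=h/\alpha$ for some $h\in H$. In particular, $u,v$ is a basis of $\F_q^2$.

Let $\xi$ be a common neighbor of $Hu$ and $Hv$, and take $a\in\xi^*$. By (a), both $[a,u]$ and $[a,v]$ lie in $H$. Expanding $a$ in the basis $u,v$ gives
\begin{equation}\label{eq:expansion}
  a=\frac{[a,v]\,u+[a,u]\,v}{[u,v]}=\alpha(h'u+h''v)
\end{equation}
for some $h',h''\in H$. Since $H\subseteq\F_r$, equation \eqref{eq:trace-zero} yields
\[
  \Tr(a_1)=h'\Tr(\alpha u_1)+h''\Tr(\alpha v_1)=0.
\]
By (b), the vertex $\xi$ is a point. It is adjacent to $Hu$, so it lies in $P_\alpha$.

Now let $t=1$, and identify orbits with vectors. Then $a=\alpha\xi$, so \eqref{eq:expansion} gives $\xi=u+v$, and therefore $u_1+v_1\in X_\alpha$. Conversely, if $u_1+v_1\in X_\alpha$, then $u+v\in P_\alpha$ and
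\[
  \alpha[u+v,u]=\alpha[u+v,v]=\alpha[u,v]=1.
\]
Thus $u+v$ is adjacent to both $u$ and $v$.
\end{proof}

\section{Triangle removal and the final count}

Throughout this section, we keep the notation of Section~2. We compare our graphs with the following form of the K\H{o}v\'ari--S\'os--Tur\'an bound~\cite{KST}, whose short proof we include.

\begin{lemma}\label{lem:benchmark}
For all $n,t\ge1$,
\[
  z(n,K_{2,t+1})\le\sqrt t\,\Big(\frac n2\Big)^{3/2}+n.
\]
\end{lemma}

\begin{proof}
Take a $K_{2,t+1}$-free bipartite graph with $e>0$ edges and parts of sizes $a$ and $b$, where $a+b=n$. Counting two-edge paths with both ends in the first part, and using convexity, gives $e^2/b-e\le ta^2$. Hence $e\le a\sqrt{tb}+b$. By symmetry, $e\le b\sqrt{ta}+a$. Therefore
\[
  e-n\le\min\{a\sqrt{tb},\,b\sqrt{ta}\}\le\sqrt t\,(ab)^{3/4}\le\sqrt t\,(n/2)^{3/2}.\qedhere
\]
\end{proof}

For Theorem~\ref{thm:main}, we count the triangles exactly.

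\begin{lemma}\label{lem:exact-removal}
Let $r=4$ and $t=1$. Then $G[P]$ has a triangle-free subgraph with exactly
\[
  \frac{7q^3}{128}+\frac{q(q-2)(q-4)}{48}
\]
edges.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:triangles}, the triangles of $G$ are pairwise edge-disjoint. We delete one edge from each of them. Put
\[
  S_\alpha:=|\{(x,y)\in X_\alpha^2:x+y\in X_\alpha\}|.
\]
For each $(x,y)\in X_\alpha^2$, there are exactly $q$ ordered pairs $(u,v)$ of adjacent points with $u_1=x$ and $v_1=y$. A triangle contains six ordered pairs of adjacent points. By Lemma~\ref{lem:triangles}, the class $P_\alpha$ thus contains $qS_\alpha/6$ triangles, and it retains
\begin{equation}\label{eq:retained}
  q\left(\frac{|X_\alpha|^2}{2}-\frac{S_\alpha}{6}\right)
\end{equation}
edges.

First let $\alpha=\theta+c$, and put $m:=q/16$. The set $X_\alpha$ is the union of the fibers of \eqref{eq:label} over the three pairs $(a,ca)$ with $a\in\F_4^*$. Each fiber has $m$ elements. The sum of two elements of $X_\alpha$ lies in $X_\alpha$ exactly when they belong to different fibers. Hence $|X_\alpha|=3m$ and $S_\alpha=6m^2$, and \eqref{eq:retained} equals
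\[
  \frac72m^2q=\frac{7q^3}{512}.
\]
There are four such classes, and together they retain $7q^3/128$ edges.

Now let $\alpha=1$, and put $m':=|X_1|=q/4-1$. Since $X_1\cup\{0\}$ is an additive group of exponent two, the sum of two elements of $X_1$ lies in $X_1$ exactly when they are distinct. Hence $S_1=m'(m'-1)$, and \eqref{eq:retained} equals
\[
  \frac{qm'(2m'+1)}{6}=\frac{q(q-2)(q-4)}{48}.\qedhere
\]
\end{proof}

For larger $t$ the triangles may overlap. It will be enough to keep slightly more than half of the edges inside the classes.

\begin{lemma}\label{lem:random-removal}
If every edge of a graph $J$ lies in at most $t$ triangles, then $J$ has a triangle-free subgraph with at least $(\frac12+2^{-t-2})e(J)$ edges.
\end{lemma}

\begin{proof}
Choose two independent, uniformly random maps $f,g\colon V(J)\to\{0,1\}$. Keep an edge $xy$ if $f(x)\ne f(y)$. Keep it also if $g(x)\ne g(y)$ and $f$ is constant on the set consisting of $x$, $y$ and all their common neighbors. These two events are disjoint. The first has probability $\frac12$, and the second has probability at least $\frac12\cdot2^{-t-1}$. So some choice of $f$ and $g$ keeps the required number of edges.

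Consider a triangle of $J$. If $f$ is not constant on it, then it can be labeled $xyz$ with $f(x)=f(y)\ne f(z)$, and the edge $xy$ is not kept. If $f$ is constant on it, then it has an edge whose ends have the same value of $g$, and that edge is not kept. Thus the kept edges form a triangle-free graph.
\end{proof}

The last lemma turns edges into cycles. We write $\N(F,J)$ for the number of copies of $F$ in $J$.

\begin{lemma}\label{lem:cycle-count}
Fix $\ell\ge3$. Let $J$ be a $C_4$-free graph with at most $2q^2$ vertices, maximum degree at most $q$, and average degree $d$. Then
\[
  \N(C_{2\ell},J)\ge\frac{d^{2\ell}}{4\ell}-O_\ell(q^{2\ell-1}).
\]
\end{lemma}

\begin{proof}
Let $W_j$ be the maximum, over all vertices $v$, of the number of closed walks of length $j$ starting at $v$. Then $W_1=0$ and $W_2\le q$. For $j\ge3$, choose the first $j-2$ steps of such a walk. If they end at a vertex other than $v$, then there is at most one completion, because $J$ is $C_4$-free. If they end at $v$, then there are at most $q$ completions. Hence $W_j\le q^{j-2}+qW_{j-2}$, and induction gives $W_j=O_j(q^{j-2})$ for every $j\ge3$.

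A closed walk of length $2\ell$ that is not a cycle splits, after a rotation, into two closed walks starting at the same vertex. Their lengths are $i$ and $2\ell-i$ for some $2\le i\le\ell$. Since $2\ell-i\ge3$, the number of such walks is at most
\[
  2\ell\cdot2q^2\sum_{i=2}^{\ell}W_iW_{2\ell-i}=O_\ell(q^{2\ell-1}).
\]
The adjacency matrix $A$ of $J$ has an eigenvalue of at least $d$, so the total number of closed walks of length $2\ell$ is $\operatorname{tr}(A^{2\ell})\ge d^{2\ell}$. Each copy of $C_{2\ell}$ accounts for $4\ell$ of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G=G(q,4,1)$. Let $G_q$ be the spanning subgraph of $G$ formed by all edges between $P$ and $L$ and the subgraph of $G[P]$ given by Lemma~\ref{lem:exact-removal}. It is $C_4$-free by Lemma~\ref{lem:codegree}. It is triangle-free because, by Lemma~\ref{lem:triangles}, every triangle of $G$ lies in $P$.

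By Lemmas~\ref{lem:degrees} and~\ref{lem:exact-removal}, the graph $G_q$ has
\[
  n_q:=q(q-1)+\frac34q^2=\frac74q^2-q
\]
vertices, and
\[
  e(G_q)=\frac34q^2(q-1)+\frac{7q^3}{128}+\frac{q(q-2)(q-4)}{48}
  =\frac{317}{384}q^3-\frac78q^2+\frac16q.
\]
Consequently, as $q\to\infty$,
\begin{equation}\label{eq:ratio}
  \frac{e(G_q)^2}{(n_q/2)^3}\longrightarrow
  \left(\frac{317}{384}\right)^2\left(\frac87\right)^3
  =\frac{100489}{98784}=\gamma^2.
\end{equation}
This proves the bound on the upper limit.

For the last assertion, let $n_q\le n\le1.003\,n_q$, and add $n-n_q$ isolated vertices to $G_q$. By \eqref{eq:ratio} and Lemma~\ref{lem:benchmark},
\[
  \frac{\ex(n,\{C_3,C_4\})}{z(n,C_4)}\ge\frac{\gamma}{1.003^{3/2}}-o(1),
\]
which is greater than $1.004$ for all sufficiently large $q$. Since $n_{4q}/n_q\to16$, the union of the intervals $[n_q,1.003\,n_q]$ has positive lower density.
\end{proof}

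\begin{proof}[Proof of Theorem~\ref{thm:k2s}]
Put $t:=s-1$ and $\eta:=2^{-t-2}$. Since $t$ is odd, it divides $2^j-1$ for infinitely many $j$. Fix a power of two $r>10\cdot2^t$ with $t\mid r-1$, and let $G=G(q,r,t)$, where $q=r^k$ and $k\to\infty$.

Since $q\ge r^2$, Lemma~\ref{lem:basic} gives $|X_\alpha|\ge(r-1)q/r^2$ for all $\alpha\in\mathcal A$. Hence, by Lemma~\ref{lem:degrees},
\[
  e(G[P])\ge\frac{(r+1)(r-1)^2}{r^4}\cdot\frac{q^3}{2t}
  \ge\left(\frac1r-\frac2{r^2}\right)\frac{q^3}{2t}.
\]
By Lemma~\ref{lem:codegree}, every edge lies in at most $t$ triangles. Apply Lemma~\ref{lem:random-removal} to $G[P]$, and keep all edges between $P$ and $L$. The resulting graph $G'$ is $\{C_3,K_{2,s}\}$-free by Lemmas~\ref{lem:codegree} and~\ref{lem:triangles}. It satisfies
\begin{align*}
  e(G')
  &\ge\frac{q^3}{t}\left(1-\frac1r+\Big(\frac14+\frac\eta2\Big)\Big(\frac1r-\frac2{r^2}\Big)-o(1)\right)\\
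  &\ge\frac{q^3}{t}\left(1-\frac3{4r}+\frac{\eta}{2r}-\frac1{r^2}-o(1)\right).
\end{align*}

On the other hand, $G'$ has $n\le(2-1/r)q^2/t$ vertices. Lemma~\ref{lem:benchmark} and the inequality $(1-x)^{3/2}\le1-\frac32x+x^2$, valid for $0\le x\le1$, give
\[
  z(n,K_{2,s})\le\frac{q^3}{t}\left(1-\frac3{4r}+\frac1{4r^2}+o(1)\right).
\]
Our choice of $r$ ensures that $\eta/(2r)>5/(4r^2)$. Thus $e(G')$ exceeds $z(n,K_{2,s})$ by a fixed factor greater than $1$ for all sufficiently large $k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cycles}]
In a $C_4$-free bipartite graph, a copy of $C_{2\ell}$ is determined by the cyclic order of its $\ell$ vertices in the smaller part. Therefore
\[
  \ex_{bip}(n,C_{2\ell},C_4)\le\frac{(n/2)^\ell}{2\ell}.
\]
The graph $G_q$ has fewer than $2q^2$ vertices, and its maximum degree is at most $q$ by Lemma~\ref{lem:degrees}. By \eqref{eq:ratio}, its average degree is $(\gamma+o(1))\sqrt{n_q/2}$. Lemma~\ref{lem:cycle-count} now gives
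\[
  \N(C_{2\ell},G_q)\ge(\gamma^{2\ell}-o(1))\frac{(n_q/2)^\ell}{4\ell}.
\]
Dividing the two bounds proves the stated inequality. Finally, $\gamma^2>1.0172$ and $1.0172^{41}>2$.
\end{proof}

\section*{Declaration on the use of AI}

This paper, including its construction and proofs, was produced by an AI system.

\end{document}
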